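\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\renewcommand{\S}{\mathbf{S}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\Nl}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\laplace}{\Delta}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\title{Higher-order asymptotics for the thin-film equation with weak slippage}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study spreading droplets governed by $\partial_t h+\grad\cdot(h^n\grad\laplace h)=0$ with zero contact angle, in any dimension $N\ge2$ and for any exponent $3/2<n<3$. This includes Navier slip on a planar substrate. We prove that the source-type solution is asymptotically stable under perturbations without symmetry, determine the sharp rate, and expand the film and its contact line to all orders for large times. The linearized operator is not self-adjoint, and its coefficients are not explicit. We show that its spectrum is nevertheless real, and that eigenvalues of angular degree $\ell$ are at least $\ell$. The proof rests on a change of unknowns which turns the eigenvalue problem into a cooperative tridiagonal system.
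\end{abstract}

\section{Introduction}

\subsection{Motivation}

In the lubrication approximation, the height $h\ge0$ of a viscous droplet that completely wets a flat substrate $\R^N$ obeys the thin-film equation
\begin{equation}\label{tfe}
\begin{aligned}
\partial_t h+\grad\cdot(h^n\grad\laplace h)&=0&&\text{in }\{h>0\},\\
h=|\grad h|=|h^n\grad\laplace h|&=0&&\text{on }\partial\{h>0\}.
\end{aligned}
\end{equation}
The free boundary $\partial\{h>0\}$ is called the contact line, and the physical dimension is $N=2$. The exponent $n$ encodes the friction law: $n=1$ describes a Hele-Shaw cell, $n=2$ Navier slip, and $n=3$ the no-slip condition. For $0<n<3$ there are self-similar source-type solutions \cite{BPW,FB}, which are expected to govern the long-time behavior of droplets.

For the porous medium equation, the corresponding picture is very precise. Angenent \cite{An} expanded one-dimensional solutions to all orders around the Barenblatt solution. Seis \cite{Se15} reached every order in all dimensions by means of invariant manifolds, and proposed his analysis as a model for the thin-film equation. For $n=1$ this program has been carried out. Convergence to self-similarity is proved in \cite{CT,MMS}, the spectrum is computed in \cite{BW,MS}, classical solutions are constructed in \cite{Gn,Se18}, and higher-order asymptotics are obtained in \cite{SW}. See \cite{GI} for linear mobility with gravity. The results on \eqref{tfe} in this list use features peculiar to $n=1$: the profile is a polynomial, the rescaled equation is a gradient flow, and its linearization is a polynomial in the linearized porous medium operator.

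All of these features are lost for $n\neq1$. The profile is known only through a differential equation, and for $n>3/2$ it is not even a smooth function times a power of the distance to the contact line \cite{GGO}. Classical solutions have been constructed near traveling waves, for $N=1$ in \cite{GGKO,GW} and for $N=n=2$ by Gnann and Petrache \cite{GP}. Bernoff and Witelski \cite{BW} found numerically that the one-dimensional source-type solution is linearly stable, and Galaktionov and Harwin \cite{GH} discuss the difficulties caused by the lack of symmetry of the linearized operator. We know of no proof in the literature that a circular droplet with Navier slip is stable, even at the linear level.

In this paper we prove nonlinear stability and obtain the complete long-time asymptotics for
\[
N\ge2\quad\text{and}\quad \tfrac32<n<3,
\]
which we assume throughout. The results concern small perturbations. We make no claim about weak solutions with large data or about $n\le3/2$.

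The main obstacle is to locate the spectrum. We measure a perturbation of any angular degree relative to the translation mode. In suitable variables, the eigenvalue problem then becomes a system of four first-order equations in which each unknown is coupled to its neighbors only, with coefficients of one sign. These signs follow from two elementary properties of the profile. For real systems of this kind the number of sign changes is monotone \cite{Sch,MPS}. We use a version of this classical principle for complex solutions. The same argument settles the model problem at the contact line, and thereby also yields the linear estimates needed for the nonlinear theory.

\subsection{Stability and expansion of the contact line}

Set $\nu=3/n\in(1,2)$. By Ferreira and Bernis \cite{FB}, there is a radial function $U\in C^1(\R^N)$ which is smooth and positive in the unit ball $B_1$, vanishes outside, and satisfies
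\begin{equation}\label{profile}
U^{n-1}\grad\laplace U=y\quad\text{in }B_1,\qquad \lim_{|y|\uparrow1}\frac{U(y)}{(1-|y|)^{\nu}}=A>0 .
\end{equation}
The source-type solution is
\[
h_*(t,x)=R^{-N}U(x/R),\qquad R=R(t)=\big(1+(Nn+4)t\big)^{\frac1{Nn+4}}.
\]
Other masses are reached by scaling. We consider initial data of the form
\begin{equation}\label{data}
h_0\big(e^{w_0(y)}y\big)=e^{4w_0(y)/n}\,U(y)\quad\text{for }y\in B_1,\qquad \int h_0\,dx=\int U\,dy,
\end{equation}
with $h_0=0$ elsewhere. The function $w_0$ will be small in a Banach space $D$ defined in Section \ref{S2}, which contains $C^k(\overline{B_1})$ for large $k$. Thus both the height and the contact line may be perturbed, and no symmetry is required.

\begin{theorem}[Stability of the source-type solution]\label{T1}
There exists $\eps>0$ with the following property. If $h_0$ is given by \eqref{data} with $\|w_0\|_D\le\eps$, then \eqref{tfe} has a global solution $h$ with initial value $h_0$, and
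\[
\|h(t)-h_*(t)\|_{L^\infty}\lesssim R(t)^{-N-1}.
\]
Moreover, there are $b\in\R^N$ and $\gamma>1$ such that
\[
\|h(t)-h_*(t,\,\cdot-b)\|_{L^\infty}\lesssim R(t)^{-N-\gamma}.
\]
There are such data with $b\ne0$, so that the first rate is sharp.
\end{theorem}

Let $\Lambda$ be the set of all finite sums of positive eigenvalues of the linearized operator. By Theorem \ref{T3} below, $\Lambda$ is a locally finite subset of $[1,\infty)$.

\begin{theorem}[Corrections of all orders]\label{T2}
In the situation of Theorem \ref{T1}, the contact line is a radial graph $\{\Gamma(t,\theta)\theta:\theta\in\S^{N-1}\}$. There are polynomials $p_\lambda$ with coefficients in $C(\S^{N-1})$ such that, for every $\gamma\notin\Lambda$ with $\gamma>1$,
\[
\Gamma(t,\theta)=R+b\cdot\theta+\sum_{\lambda\in\Lambda,\ 1<\lambda<\gamma}R^{1-\lambda}\,p_\lambda(\log R,\theta)+O(R^{1-\gamma})
\]
uniformly in $\theta$.
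\end{theorem}

In particular, the distance between the contact line and the sphere $\partial B_{R(t)}(b)$ tends to zero without any rescaling. Since all exponents are real, no term in the expansion oscillates in time.

The paper is organized as follows. In Section \ref{S2} we pass to a fixed domain and state the main theorems for the new variable. Section \ref{S3} derives Theorems \ref{T1} and \ref{T2} from them. Section \ref{S4} treats the linear problem, and Section \ref{S5} the nonlinear one.

\section{New variables and main theorems}\label{S2}

We regard radial functions as functions of $s=|y|^2/2$, denote derivatives in $s$ by primes, and write
\[
\rho=\tfrac12-s,\qquad a=-U',\qquad m=U^n,\qquad Z=\tfrac4nU+2sa .
\]
The equation in \eqref{profile} reads
\begin{equation}\label{ode}
2sU'''+(N+2)U''=U^{1-n}.
\end{equation}
Multiplying by $s^{N/2}$ and integrating, we find $U''>0$. Since $U'$ vanishes at the boundary, also $a>0$ in $B_1$. These are the two properties of the profile mentioned in the introduction. Integrating and differentiating \eqref{ode} gives, for all $i\ge0$,
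\begin{equation}\label{asy}
U^{(i)}=(1+o(1))(-\partial_\rho)^iA\rho^\nu\quad\text{as }\rho\downarrow0,\qquad A^{-n}=\nu(\nu-1)(2-\nu).
\end{equation}
In particular $Z>0$ in $B_1$, $Z/a\to1$ and $m/\rho^3\to A^n$.

The substitution $h(t,x)=R^{-N}u(\tau,\xi)$ with $\tau=\log R$ and $\xi=x/R$ turns \eqref{tfe} into
\begin{equation}\label{conf}
\partial_\tau u+\grad_\xi\cdot(u^n\grad_\xi\laplace_\xi u-\xi u)=0 .
\end{equation}
Following an idea of Koch \cite{Ko} and Seis \cite{Se15}, we choose variables in which the stationary solutions become constants:
\begin{equation}\label{change}
\xi=e^{w(\tau,y)}y,\qquad u(\tau,\xi)=e^{4w(\tau,y)/n}U(y),\qquad y\in B_1 .
\end{equation}
If $|\grad w|<1$, the first map is increasing along rays, hence invertible. The chain rule gives
\begin{equation}\label{chain}
\grad_\xi=e^{-w}\Big(\grad-\frac{\grad w}{1+y\cdot\grad w}\,y\cdot\grad\Big),\qquad \partial_\tau u=\frac{e^{4w/n}Z}{1+y\cdot\grad w}\,\partial_\tau w .
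\end{equation}
Therefore \eqref{conf} becomes the \emph{perturbation equation}
\begin{equation}\label{pert}
\partial_\tau w+\Nl(w)=0,\qquad \Nl(w)=\frac{1+y\cdot\grad w}{e^{4w/n}Z}\,\grad_\xi\cdot(u^n\grad_\xi\laplace_\xi u-\xi u).
\end{equation}
We have $\Nl(0)=0$ and $\Nl(w+c)=\Nl(w)$ for constants $c$. The linearization at $0$ is
\[
\L w=Z^{-1}L(Zw),\qquad L\varphi=\grad\cdot\big(m\grad\laplace\varphi+(n-1)y\varphi\big).
\]

We next define the function spaces. Let $\Pi_\ell$ be the projection onto the spherical harmonics of degree $\ell$, acting in the angular variable. We say that $f$ has \emph{degree} $\ell$ if $\Pi_\ell f=f$. Fix a smooth radial cut-off $\chi\ge0$ with $\chi=0$ for $|y|\le1/2$ and $\chi=1$ for $|y|\ge3/4$. With $|f|_r=\|f(r\,\cdot)\|_{L^2(\S^{N-1})}$, we set
\[
\|f\|_0=\Big(\int_0^1|f|_r^2\,dr\Big)^{1/2}+\sup_r|\chi f|_r,\qquad \|w\|_4=\|w\|_0+\sum_{j=1}^4\|\rho^{j-1}\grad^jw\|_0,
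\]
and
\[
\|f\|_X=\sum_{\ell\ge0}(1+\ell)^N\|\Pi_\ell f\|_0,\qquad \|w\|_D=\sum_{\ell\ge0}(1+\ell)^N\|\Pi_\ell w\|_4 .
\]
The spaces $X$ and $D$ consist of the functions of finite norm for which all $\chi\Pi_\ell f$, respectively all $\chi\rho^{j-1}\grad^j\Pi_\ell w$, are continuous on $\overline{B_1}$. No boundary condition is imposed. Smooth functions are dense in $X$. The embedding $D\subset X$ is compact, by the Arzel\`a--Ascoli theorem in each degree and because $\ell\|\Pi_\ell w\|_0\lesssim\|\grad\Pi_\ell w\|_0$.

\begin{theorem}[The spectrum of the linearized operator]\label{T3}
The operator $-\L$ with domain $D$ generates an analytic semigroup on $X$ and has compact resolvent. All eigenvalues of $\L$ are real. More precisely:
\begin{enumerate}
\item An eigenvalue with an eigenfunction of degree $\ell\ge1$ satisfies $\lambda\ge\ell$.
\item An eigenvalue with a radial eigenfunction satisfies $\lambda=0$ or $\lambda\ge Nn+4$.
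\item The eigenvalues $0$ and $1$ are semisimple. Their eigenfunctions are the constants and the functions $(a/Z)\,b\cdot y$, respectively.
\end{enumerate}
\end{theorem}

The eigenvalues $0$, $1$ and $Nn+4$ come from changes of mass, translations in space and translations in time. The first item excludes fingering in a quantitative way: a mode of degree $\ell$ decays at least like $R^{-\ell}$.

For a Banach space $E$ and $\gamma>0$, let $\Y_\gamma(E)$ be the space of all $v\in C([0,\infty);E)$ for which
\[
\sup_{\tau>0}e^{\gamma\tau}\Big(\|v(\tau)\|_E+\sup_{0<\delta\le\min\{\tau,1\}}\Big(\frac{\min\{\tau,1\}}{\delta}\Big)^{1/2}\|v(\tau+\delta)-v(\tau)\|_E\Big)<\infty .
\]

\begin{theorem}[Well-posedness for the perturbation equation]\label{T4}
If $\|w_0\|_D$ is sufficiently small, then \eqref{pert} has a solution $w\in C^1([0,\infty);X)$ with $w(0)=w_0$, and there is a constant $w_\infty$ such that
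\[
|w_\infty|+\|w-w_\infty\|_{\Y_{3/4}(D)}\lesssim\|w_0\|_D .
\]
It is the only solution for which the left-hand side is small.
\end{theorem}

\begin{theorem}[Complete asymptotic expansion]\label{T5}
Let $w$ be as in Theorem \ref{T4}. There are polynomials $P_\lambda$ with coefficients in $D$ such that, for every $\gamma\notin\Lambda$,
\[
\Big\|w(\tau)-w_\infty-\sum_{\lambda\in\Lambda,\ \lambda<\gamma}e^{-\lambda\tau}P_\lambda(\tau)\Big\|_D\lesssim e^{-\gamma\tau}.
\]
The leading term is $P_1=(a/Z)\,b\cdot y$ for some $b\in\R^N$. It differs from the spectral projection of $w_0$ onto the eigenvalue $1$ by $O(\|w_0\|_D^2)$.
\end{theorem}

\section{Higher-order asymptotics for the film height}\label{S3}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $w$ be given by Theorem \ref{T4}, and define $u$ by \eqref{change}, extended by zero. By \eqref{chain}, equation \eqref{conf} holds almost everywhere in $\{u>0\}$, with all terms locally square integrable. The proof of Lemma \ref{Lan} below shows that $\grad w$ is bounded and small, and that
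\[
|\grad_\xi u|\lesssim\rho^{\nu-1},\qquad |u^n\grad_\xi\laplace_\xi u|\lesssim\rho^\nu .
\]
Hence the boundary conditions in \eqref{tfe} hold. Since $\partial_\tau w$ is bounded near $\partial B_1$, a cut-off in $\rho$ shows that $u$ is a distributional solution in all of $\R^N$. In particular the mass
\[
\int u\,d\xi=\int e^{(N+4/n)w}(1+y\cdot\grad w)\,U\,dy
\]
is conserved, and \eqref{data} forces $w_\infty=0$.

Write $\delta=e^{-\tau}=1/R$. By Theorem \ref{T5}, $w=\delta(a/Z)\,b\cdot y+O(\delta^\gamma)$ uniformly for some $\gamma\in(1,\nu)$. We have $U\in C^{1,\nu-1}(\R^N)$ and $\grad U=-ay$. Taylor's formula at $\xi=e^wy$ therefore gives
\[
u(\tau,\xi)-U(\xi-\delta b)=Zw-\delta a\,b\cdot y+O(\delta^\nu)=O(\delta^\gamma).
\]
Outside the support of $u$ we have $|\xi-\delta b|\ge1-C\delta$, so that $U(\xi-\delta b)=O(\delta^\nu)$. This is the second estimate of Theorem \ref{T1}, and the first follows because $U$ is Lipschitz. If $w_0$ is a small nonzero multiple of $(a/Z)y_1$ plus the constant that adjusts the mass, then $b\ne0$ by the last statement of Theorem \ref{T5}.

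Finally, $\Gamma(t,\theta)=Re^{w(\tau,\theta)}$. We insert the expansion of Theorem \ref{T5} into the exponential series. Since $\Lambda$ is closed under addition and $a/Z=1$ on $\partial B_1$, this proves Theorem \ref{T2}.
\end{proof}

\section{The linear problem}\label{S4}

In this section we prove Theorem \ref{T3}. Subsection \ref{S41} contains the algebraic reduction, and Subsection \ref{S42} the monotonicity principle. We locate the eigenvalues in Subsections \ref{S43} and \ref{S44}, and estimate the resolvent in Subsection \ref{S45}.

\subsection{A tridiagonal system}\label{S41}

We treat two problems at once.

\emph{The ball.} Let $H$ be a harmonic polynomial, homogeneous of degree $\ell$. We consider $\varphi=Hf(s)$ for $0\le s<1/2$, and put
\[
\sigma=2s,\qquad M=N+2\ell,\qquad k=\ell-1 .
\]

\emph{The half-line.} Let $\kappa\ge0$. The model for $L$ at the contact line, at tangential frequency $\kappa$, is
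\[
L^\kappa=(\partial_\rho m\partial_\rho-\kappa^2m)(\partial_\rho^2-\kappa^2)-(n-1)\partial_\rho\quad\text{on }(0,\infty),
\]
where now $U=A\rho^\nu$ and $m=U^n$. We write $s=-\rho$, $H=e^{\kappa s}$ and $\varphi=Hf(s)$, and put
\[
\sigma=1,\qquad M=2\kappa,\qquad k=\ell=\kappa .
\]

In both cases, \eqref{ode} and \eqref{asy} give
\begin{equation}\label{id}
\sigma U'''+MU''=U^{1-n}+2kU'' .
\end{equation}
Let $g=\sigma f''+Mf'$ and $J=mg'+(n-1)f$. In the ball, $\laplace(Hf)=Hg$ and $y\cdot\grad(Hg)=H(2sg'+\ell g)$. It follows that
\begin{equation}\label{Lform}
L(Hf)=H\big[\sigma J'+MJ+\ell\,\big(m'g-(n-1)f\big)\big],
\end{equation}
and the same formula holds for $L^\kappa$. We introduce the unknowns
\[
v_1=\frac fa,\qquad v_2=v_1',\qquad v_3=\frac{g+U^{1-n}v_1}{U''},\qquad v_4=\frac JU .
\]

\begin{lemma}\label{Ltri}
Let $\mu=\lambda-\ell$. The equation $L\varphi=\lambda\varphi$, respectively $L^\kappa\varphi=\lambda\varphi$, is equivalent to
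\begin{equation}\label{sys}
\begin{aligned}
v_1'&=v_2,\\
\sigma v_2'&=\frac{U''}{a}(2kv_1+v_3)+\Big(\frac{2\sigma U''}{a}-M\Big)v_2,\\
v_3'&=\frac{U^{1-n}}{U''}(v_2+v_4)-\frac{U'''}{U''}v_3,\\
\sigma v_4'&=\frac aU\,\mu v_1+\ell\,\frac{|m'|U''}{U}v_3+\Big(\frac{\sigma a}{U}-M\Big)v_4 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Insert $f=av_1$ into the definition of $g$ and use \eqref{id}. This gives
\[
g+U^{1-n}v_1=\sigma av_2'+(Ma-2\sigma U'')v_2-2kU''v_1,
\]
which is the second equation. Next, $(U^{1-n})'=(n-1)a/m$ and $g'=(J-(n-1)av_1)/m$. Hence $(U''v_3)'=U^{1-n}(v_2+v_4)$, which is the third. Finally, $m'U^{1-n}=-na$ yields $m'g-(n-1)f=m'U''v_3+av_1$. By \eqref{Lform}, the eigenvalue equation thus reads $\sigma J'+MJ=\mu av_1-\ell m'U''v_3$. As $m'<0$, this is the last equation.
\end{proof}

We now describe the behavior at the contact line, using the variable $t=-\log\rho$ and a dot for $d/dt$. By \eqref{asy}, the system \eqref{sys} takes the form $\dot v=(B_++o(1))v$ as $t\to\infty$, where $\dot v=B_+v$ stands for
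\begin{equation}\label{lim}
\begin{aligned}
\dot v_1&=0,&\dot v_2&=(\nu-1)(2kv_1+2v_2+v_3),\\
\dot v_4&=\nu(\mu v_1+v_4),\qquad&\dot v_3&=(2-\nu)(v_2-v_3+v_4).
\end{aligned}
\end{equation}
The block acting on $(v_2,v_3)$ has determinant $-3(\nu-1)(2-\nu)<0$. Hence $B_+$ has two positive eigenvalues, the eigenvalue $0$, and one negative eigenvalue $-\beta$.

By \eqref{asy} and the first three equations in \eqref{sys}, the vector $v$ is bounded near $\rho=0$ if and only if $W$ and $\rho^{i-1}\partial_\rho^iW$, $1\le i\le3$, are bounded there. Here $W$ is the radial part of $\varphi/Z$, respectively $W=\rho^{1-\nu}\varphi$. The same equivalence holds for convergence as $\rho\downarrow0$.

\begin{lemma}\label{Lright}
Let $v\neq0$ solve \eqref{sys} and be bounded near $\rho=0$. Then one of the following holds as $\rho\downarrow0$:
\begin{enumerate}
\item[(i)] $v/v_1\to\big(1,\ \frac13(\mu-2k),\ -\frac23(\mu+k),\ -\mu\big)$;
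\item[(ii)] $v_1/(\rho v_2)\to-1/(1+\beta)$, $\ \dot v_2/v_2\to-\beta$, and $v_3/v_2$ has a negative limit.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Perron's theorem \cite[Chapter X, \S11]{Ha}. It states that a nonzero solution of $\dot v=(B_++o(1))v$ has an exponential rate equal to the real part of an eigenvalue of $B_+$, and that its components in the spectral subspaces with other real parts are $o(|v|)$. Here the rate is $0$ or $-\beta$. The kernel of $B_+$ is spanned by the vector in (i). The eigenvector for $-\beta$ has $v_1=v_4=0$ and $(\nu-1)v_3=-(2(\nu-1)+\beta)v_2$. In that case $\dot v_2/v_2\to-\beta$, and $v_1(t)=-\int_t^\infty e^{-t'}v_2(t')\,dt'$ gives the first limit in (ii).
\end{proof}

\subsection{A monotone angle}\label{S42}

Fix $\mu\in\C\setminus\{0\}$, and take arguments in $(-\pi,\pi]$. We extend $v\in\C^4\setminus\{0\}$ to a sequence by $v_{j+4}=\mu v_j$. Delete the zeros of this sequence and measure the angle in $[0,\pi]$ between consecutive entries. Let $\Theta(v)$ be the sum of these angles over one period.

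By the triangle inequality on the circle, deleting an entry from each period does not increase this sum. Therefore $\Theta$ is lower semicontinuous. It is also unchanged if the components are multiplied by positive numbers.

We call a linear system \emph{cooperative} if it has the form
\[
v_j'=c_j^-v_{j-1}+c_j^0v_j+c_j^+v_{j+1},\qquad j=1,\dots,4,
\]
with continuous real coefficients and $c_j^\pm\ge0$. Recall that $v_5=\mu v_1$. Thus \eqref{sys} is cooperative whenever $k\ge0$.

\begin{lemma}\label{Lmon}
Along a nonzero solution of a cooperative system, $\Theta(v(s))$ is nonincreasing.
\end{lemma}

\begin{proof}
Let $\delta\ge0$. Inserting $v_j+\delta v_{j\pm1}$ between $v_j$ and $v_{j\pm1}$ leaves the sum of angles unchanged, and deleting $v_j$ afterwards does not increase it. Hence the operation $v_j\mapsto v_j+\delta v_{j\pm1}$ does not increase $\Theta$. The solution operator is a limit of products of such operations and of positive diagonal matrices. We conclude by lower semicontinuity.
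\end{proof}

The next lemma turns a growth condition at the left endpoint into a bound on $\Theta$. Let $P=\{v_2=v_4=0\}$.

\begin{lemma}\label{Lleft}
Let $v\ne0$ solve a cooperative system. Suppose that, after multiplying the components by positive functions and passing to a new increasing variable $\varsigma$, the system reads $dv/d\varsigma=(B+o(1))v$ as $\varsigma\to-\infty$. Suppose further that, for some $c\in\R$:
\begin{enumerate}
\item $B$ has two eigenvalues on each side of the line $\re z=c$;
\item the invariant subspace $E$ belonging to those on the left satisfies $E\cap P=\{0\}$;
\item $v=O(e^{c\varsigma})$ as $\varsigma\to-\infty$.
\end{enumerate}
Then $\Theta(v)\le2\pi-|\arg\mu|$ everywhere.
\end{lemma}

\begin{proof}
On $P$, the angle $\Theta$ is at most the sum of two sides of the triangle on the circle with vertices in the directions $v_1,v_3,\mu v_1$. The perimeter of such a triangle is at most $2\pi$, and the third side is $|\arg\mu|$. Hence $\Theta\le2\pi-|\arg\mu|$ on $P\setminus\{0\}$. This includes the case in which $v_1$ or $v_3$ vanishes, where $\Theta=|\arg\mu|\le\pi$.

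Exponential dichotomies persist under small perturbations \cite[Lecture 4]{Co}. Near $-\infty$ there is thus an invariant family of planes $E(\varsigma)\to E$ along which solutions grow forward at most like $e^{(c-\delta)\varsigma}$, for some $\delta>0$. Let $\varsigma_i\to-\infty$. As $E\oplus P=\C^4$, we can choose $e_i\in E(\varsigma_i)$ with $v(\varsigma_i)+e_i\in P$ and $|e_i|\lesssim e^{c\varsigma_i}$. At any fixed point, the solution with value $e_i$ at $\varsigma_i$ is $O(e^{\delta\varsigma_i})$. Hence $v$ is a pointwise limit of solutions which start in $P$. Lemma \ref{Lmon} and lower semicontinuity finish the proof.
\end{proof}

\subsection{Nonradial modes and the model problem}\label{S43}

\begin{prop}\label{Pnon}
\begin{enumerate}
\item If $w\in D\setminus\{0\}$ has degree $\ell\ge1$ and $\L w=\lambda w$, then $\lambda\in[\ell,\infty)$.
\item Let $W$ and $\rho^{i-1}\partial_\rho^iW$, $1\le i\le4$, be bounded on $(0,\infty)$, and let $\varphi=\rho^{\nu-1}W\ne0$ satisfy $L^\kappa\varphi=\lambda\varphi$. Then $\lambda\in[\kappa,\infty)$.
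\end{enumerate}
\end{prop}

\begin{proof}
In the first case $w$ is smooth in $B_1$ by elliptic regularity, and we may assume that $Zw=Hf(s)$ with $f$ smooth up to $s=0$. In both cases $v$ solves the cooperative system \eqref{sys}. Suppose that $\mu\notin[0,\infty)$, so that $|\arg\mu|>0$.

We first claim that
\begin{equation}\label{big}
\liminf_{\rho\downarrow0}\Theta(v)\ge2\pi .
\end{equation}
In case (ii) of Lemma \ref{Lright}, the angles between $v_1,v_2$ and between $v_2,v_3$ both tend to $\pi$. In case (i), let $v^*$ be the limit vector. The angle between $v_4^*=-\mu$ and $\mu v_1^*=\mu$ is $\pi$. Moreover, $v_2^*\neq0$ and $2kv_1^*+3v_2^*+v_4^*=0$. Thus the nonzero entries of $v^*$ do not lie in an open half-plane, and the angles along $v_1^*,\dots,v_4^*$ add up to at least $\pi$. So $\Theta(v^*)\ge2\pi$, and \eqref{big} follows.

It remains to check the hypotheses of Lemma \ref{Lleft}, whose conclusion contradicts \eqref{big}.

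\emph{The ball.} Take $\varsigma=\log s$. The first and third rows of $B$ vanish, and its eigenvalues are $0,0,-M/2,-M/2$. We have $E=\{v_1=v_3=0\}$, and $v$ is bounded. So $c=-M/4$ will do.

\emph{The half-line with $\kappa>0$.} Take $\varsigma=s$. The limit system is
\[
v_1'=v_2,\qquad v_2'=-2\kappa v_2,\qquad v_3'=0,\qquad v_4'=Cv_3-2\kappa v_4
\]
with a constant $C$. Its eigenvalues are $0,0,-2\kappa,-2\kappa$, and $E$ is spanned by $(1,-2\kappa,0,0)$ and $(0,0,0,1)$. Since $v$ is bounded by $e^{\kappa\rho}$ times a polynomial, we may take $c=-3\kappa/2$.

\emph{The half-line with $\kappa=0$.} Take $\varsigma=-4\rho^{1/4}$, and replace $v$ by $(v_1,\rho^{3/4}v_2,\rho^{1/2}v_3,\rho^{1/4}v_4)$. Then
\[
Bv=\big(v_2,\ (\nu-1)v_3,\ (2-\nu)v_4,\ \nu\mu v_1\big).
\]
The eigenvalues $z$ are the fourth roots of $\mu A^{-n}$. None is purely imaginary, and the two with negative real part satisfy $z_1^2=-z_2^2$. The second and fourth components of the eigenvectors are fixed multiples of $z$ and $z^3$, whence $E\cap P=\{0\}$. As $v$ grows at most polynomially, any small $c<0$ will do.
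\end{proof}

\begin{lemma}\label{Lone}
In degree $1$, the generalized eigenspace of $\L$ for the eigenvalue $1$ consists of the functions $(a/Z)\,b\cdot y$.
\end{lemma}

\begin{proof}
Here $k=\mu=0$, and $v=(1,0,0,0)$ solves \eqref{sys}. So $Ha/Z$ is an eigenfunction. Consider a real solution of $(L-1)(Hf)=cHa$ with $Hf/Z\in D$ and $c\in\{0,1\}$. It satisfies \eqref{sys} with $\mu v_1$ replaced by $c$. At $s=0$, the equations show that $v_2$ has the sign of $v_3$.

Let $c=0$. If $v_3(0)>0$, then $v_2,v_3,v_4$ are positive for all $s$, and $s^{M/2}J$ is increasing. This contradicts $J=Uv_4\to0$. The case $v_3(0)<0$ is the same. Hence $v_3(0)=0$. A solution that is regular at the origin is determined by $f(0)$ and $g(0)$, so $f$ is a multiple of $a$.

Let $c=1$. The vector $\hat v=(v_2,v_3,v_4,1)$ solves a cooperative system in which the first and last components are not coupled. We may therefore apply Lemma \ref{Lmon} with $\Theta$ defined by the factor $-1$. If $v_3(0)<0$, then for small $s$ the first two components are negative. If $v_3(0)\ge0$, then $v_4(0)>0$, and for small $s>0$ all components are positive. In both cases $\Theta(\hat v)=\pi$ near $s=0$. On the other hand, the part of \eqref{lim} acting on $(v_2,v_3,v_4)$ is hyperbolic, so that $\hat v$ converges to the equilibrium $(\frac13,-\frac23,-1,1)$ as $\rho\downarrow0$. There $\Theta=3\pi$, a contradiction.
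\end{proof}

\subsection{Radial modes}\label{S44}

For $\ell=0$ we have $k=-1$, and \eqref{sys} is not cooperative. We use other variables. Write
\[
Tf=mg'+(n-1)f,\qquad g=g_f=2sf''+Nf',
\]
so that $J=Tf$ and $Lf=2sJ'+NJ$. Equation \eqref{profile} gives $TU=nU$. Differentiating the family of stationary solutions $e^{4c/n}U(e^{-c}y)$ gives $TZ=0$.

\begin{prop}\label{Prad}
The eigenvalues of $\L$ on radial functions lie in $\{0\}\cup[Nn+4,\infty)$. The generalized eigenspace for $0$ consists of the constants.
\end{prop}

\begin{proof}
1. \emph{Factorization.} Let $\psi$ be the regular solution of $T\psi=0$ with $\psi(0)=0$ and $\psi'(0)=1$. The minors
\[
W_1=Z\psi'-Z'\psi,\qquad W_2=Zg_\psi-g_Z\psi,\qquad W_3=Z'g_\psi-g_Z\psi'
\]
satisfy
\[
2sW_1'+NW_1=W_2,\qquad W_2'=W_3,\qquad 2sW_3'+NW_3=2s(n-1)W_1/m,
\]
with $W_2(0)=NW_1(0)>0$ and $W_3(0)=0$. Hence all three are positive for $s>0$, and $W_2$ is increasing. So is $W_1$, being a weighted average of $W_2/N$.

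Let $Lf=\lambda f$ with $w=f/Z\in D\setminus\{0\}$, and set
\[
q_1=w,\qquad q_2=Z^2w'/W_1,\qquad q_3=gW_1-f'W_2+fW_3,\qquad q_4=J .
\]
The function $q_3$ is $2s$ times the Wronskian of $Z,\psi,f$. The identities of Jacobi and Liouville for Wronskians give
\begin{equation}\label{rad}
\begin{aligned}
q_1'&=\frac{W_1}{Z^2}q_2,&2sq_2'&=\frac{Z}{W_1^2}q_3,\\
q_3'+\frac N{2s}q_3&=\frac{W_1}{m}q_4,\qquad&2sq_4'+Nq_4&=\lambda Zq_1 .
\end{aligned}
\end{equation}
This is a cooperative system with $\mu=\lambda$. Since $w'$ is bounded and $W_1\ge W_1(0)$, we have $q_2\to0$ as $\rho\downarrow0$. Therefore
\begin{equation}\label{int}
q_3=s^{-N/2}\int_0^s\tilde s^{N/2}\frac{W_1J}{m}\,d\tilde s,\qquad q_2=-\int_s^{1/2}\frac{Zq_3}{2\tilde sW_1^2}\,d\tilde s .
\end{equation}

2. \emph{Reality.} Suppose that $\lambda\notin[0,\infty)$. Lemma \ref{Lleft} applies with $\varsigma=\log s$ and $c=-N/4$. Indeed, the eigenvalues of $B$ are $0,0,-N/2,-N/2$, and $E$ is spanned by $(0,0,0,1)$ and a vector $(0,1,C,0)$. Thus $\Theta(q)\le2\pi-|\arg\lambda|$.

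Lemma \ref{Lright} did not use the sign of $k$, so it applies to $f$. In case (i), $\dot v_1=O(\rho)v_1$. Hence $w$ has a nonzero limit, which we normalize to $1$, and $J/U\to-\lambda$. The function $W_1U/m\gtrsim\rho^{\nu-3}$ is not integrable. By \eqref{int}, the directions of $q_1,\dots,q_4,\lambda q_1$ tend to those of $1,\lambda,-\lambda,-\lambda,\lambda$.

In case (ii), $w/(\rho w')\to-1/(1+\beta)$ and $\rho w''/w'\to-\beta$, because $w=(a/Z)v_1$. It follows that
\[
\rho\,\frac{q_2'}{q_2}=-2(\nu-1)-\beta-\rho\,\frac{W_1'}{W_1}+o(1),\qquad W_1'\ge0 .
\]
So the angles between $q_1,q_2$ and between $q_2,q_3$ both tend to $\pi$. In either case $\liminf\Theta(q)\ge2\pi$, a contradiction.

3. \emph{The gap.} Let $\lambda>0$ and let $f$ be real. Then $\phi=J/\lambda$ satisfies $2s\phi'+N\phi=f$ and $\phi=O(U)$. By \eqref{rad} and \eqref{int},
\[
-\Big(\frac{2s^{1-N/2}}{Z}\,(s^{N/2}\phi)'\Big)'=\lambda K\phi,
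\]
where the integral operator $K$ preserves positivity. The function $f_1=2sU'+NU=(N+\frac4n)U-Z$ satisfies $Tf_1=(Nn+4)U$. Hence $\phi=U$ solves the same equation with $\lambda_1=Nn+4$ in place of $\lambda$.

Let $c=\sup|\phi|/U>0$ and $\Phi=s^{N/2}(c\lambda U/\lambda_1\mp\phi)$. Then $s^{1-N/2}\Phi'/Z$ is nonincreasing, and $\Phi$ vanishes at both endpoints. Thus $\Phi\ge0$. This gives $c\le c\lambda/\lambda_1$, that is, $\lambda\ge\lambda_1$.

4. \emph{The eigenvalue $0$.} If $\lambda=0$, then $J=0$, and $w$ is constant by \eqref{int}. If $Lf=Z$, then $s^{N/2}J$ is positive and increasing, which is incompatible with $J=O(U)$.
\end{proof}

\subsection{Resolvent estimates}\label{S45}

Let $Y$ be a spherical harmonic of degree $\ell$, and put $\kappa^2=\ell(\ell+N-2)$. For $|y|\ge1/4$, \eqref{asy} shows that $\L(W(\rho)Y)=(\L_\kappa W)Y$, where
\[
\L_\kappa=\sum_{1\le i+2j\le4}b_{ij}(\rho)\,\rho^{i+2j-1}\kappa^{2j}\partial_\rho^i .
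\]
The $b_{ij}$ are independent of $\ell$ and continuous up to $\rho=0$. There is no term with $i=j=0$, because $LZ=0$. The terms of order four are $m\,(2s\partial_\rho^2-\kappa^2/2s)^2$. Replacing $b_{ij}(\rho)$ by $b_{ij}(0)$ gives the model operator $\rho^{1-\nu}L^\kappa\rho^{\nu-1}$.

For $\re\lambda\ge0$ we set
\[
K=1+\kappa+|\lambda|,\qquad \Omega=\frac1\rho+\kappa+\Big(\frac{|\lambda|}{\rho^3}\Big)^{1/4},
\]
\[
E[W]=(K+\rho^3\kappa^4)|W|+\sum_{i=1}^4\rho^3\Omega^{4-i}|\partial_\rho^iW| .
\]
This quantity controls $\rho^{p-1}(1+\kappa)^{p-i}|\partial_\rho^iW|$ whenever $\max\{1,i\}\le p\le4$. We estimate it by a blow-up argument in the spirit of \cite{Si}.

\begin{lemma}\label{Lbd}
If $W\in C^4$ vanishes for $\rho\ge3/8$ and $E[W]$ is bounded, then
\[
\sup E[W]\lesssim\sup|(\lambda+\L_\kappa)W|+\sup|W|,
\]
uniformly in $\ell$ and $\re\lambda\ge0$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of data $(W,\kappa,\lambda)$ with $\sup E[W]=1$ along which the right-hand side tends to zero. We suppress the index and pass to subsequences freely. Let $E'$ be $E$ without the term $i=4$. The equation gives $E\lesssim E'+o(1)$. It therefore suffices to show that $E'(\rho_*)\to0$ for every sequence of points $\rho_*\le3/8$. The rescaled functions below are locally bounded in $C^4$, respectively $C^3$ in the last case. So it is enough to show that their limits vanish.

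\emph{Case 1: $K$ is bounded and $\rho_*$ stays away from $0$.} No rescaling is needed, because $W\to0$.

\emph{Case 2: $K\rho_*\to\infty$.} Let $\Omega_*=\Omega(\rho_*)$. Then $\rho_*\Omega_*\to\infty$, and $K+\rho^3\kappa^4\sim\rho^3\Omega^4$ near $\rho_*$. The functions $\rho_*^3\Omega_*^4W(\rho_*+\eta/\Omega_*)$ converge to a bounded solution on $\R$ of
\[
c_1(c_2\partial_\eta^2-\hat\kappa^2/c_2)^2V+\hat\lambda V=0,
\]
where $c_1,c_2>0$, $\re\hat\lambda\ge0$ and $\hat\kappa+|\hat\lambda|^{1/4}=1$. The symbol has no real zero, so $V=0$.

\emph{Case 3: $\rho_*\to0$ and $K\rho_*$ has a positive finite limit.} The functions $KW(\eta/K)$ converge to a function $V$ with the bounds required in the second part of Proposition \ref{Pnon}. It satisfies
\[
L^{\hat\kappa}(\eta^{\nu-1}V)=-\hat\lambda\,\eta^{\nu-1}V,\qquad \re\hat\lambda\ge0,\qquad \hat\kappa+|\hat\lambda|=1 .
\]
Since $-\hat\lambda\notin[\hat\kappa,\infty)$, we get $V=0$.

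\emph{Case 4: $\rho_*\to0$ and $K\rho_*\to0$.} We first note that $KW(\rho_*\eta)\to0$ locally uniformly in $\eta$. This is clear if $K$ is bounded. Otherwise, Case 3 gives $KW(\delta/K)\to0$ for each $\delta>0$, and $|\partial_\rho W|\le1$ then implies $K|W|\le\delta+o(1)$ on $(0,\delta/K]$. Consequently, $\lambda W$ and all terms containing $\kappa$ disappear in the limit. The functions $(\partial_\rho W)(\rho_*\eta)$ converge to a bounded solution of a third-order Euler equation on $(0,\infty)$. This equation is the part of \eqref{lim} acting on $(v_2,v_3,v_4)$, with $k=\mu=0$. Its exponents are real and nonzero, so the limit vanishes.
\end{proof}

\begin{prop}\label{Pres}
There is $\lambda_0>0$ such that $\lambda+\L:D\to X$ is invertible for $\re\lambda\ge\lambda_0$, and
\[
\|w\|_D+|\lambda|\,\|w\|_X\lesssim\|(\lambda+\L)w\|_X .
\]
\end{prop}

\begin{proof}
As $\L$ commutes with $\Pi_\ell$, it suffices to work in a fixed degree, with constants independent of $\ell$.

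1. \emph{The estimate.} The first term in $\|\cdot\|_0$ is the norm of $L^2(|y|^{1-N}dy)$, and $|y|^{1-N}$ is a Muckenhoupt $A_2$ weight. The Mikhlin multiplier theorem holds for such weights \cite{KW}. Hence for $c>0$ and $\re\lambda\ge0$, $\lambda\ne0$, the operator $\lambda+c\laplace^2$ is invertible in this space over $\R^N$, and
\[
\sum_{j\le4}|\lambda|^{1-j/4}\|\grad^jv\|\lesssim\|(\lambda+c\laplace^2)v\| .
\]
Inside $B_1$, the operator $\L$ has smooth coefficients and principal part $m\laplace^2$. Freezing the coefficients, we obtain the same estimate for $\lambda+\L$ when $|\lambda|$ is large and $v$ is supported in $B_{15/16}$.

We apply this to $\chi_0w$, where $\chi_0$ is a radial cut-off equal to $1$ on $B_{7/8}$. We apply Lemma \ref{Lbd} to the scalar product of $\chi w$ with an arbitrary normalized spherical harmonic of degree $\ell$. All commutators have order at most three and are supported in a fixed compact annulus. On that annulus, the trace theorem and interpolation give
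\[
\sup_r\sum_{j\le3}|\grad^jw|_r\le\delta\|w\|_4+C_\delta\|w\|_0
\]
for every $\delta>0$. Adding the two estimates yields
\[
\|w\|_4+|\lambda|\,\|w\|_0\lesssim\|(\lambda+\L)w\|_0+\|w\|_0 .
\]
The last term is absorbed if $\lambda_0$ is large.

2. \emph{Solvability.} For a right-hand side in $X$ that is a radial function times $Y$, the resolvent equation is an ordinary differential equation of fourth order. Near the origin it has a solution with four derivatives in $L^2(|y|^{1-N}dy)$, by the weighted theory just quoted. Such solutions form a two-dimensional affine space, since regular solutions of the homogeneous equation are parametrized by $f(0)$ and $g(0)$.

Near $\rho=0$, the equation is \eqref{sys} with a forcing term which, in the variable $t$, is continuous and has a limit. The first equation is $\dot v_1=e^{-t}v_2$. The remaining block of $B_+$ is hyperbolic with one stable direction. By variation of constants and the contraction principle on $[t_0,\infty)$, the bounded solutions form a two-dimensional affine space, and each of them converges. They therefore have the regularity required in $D$, the fourth derivative being controlled by the equation.

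By Step 1, the linear parts of these two affine planes intersect trivially. As the space of all solutions has dimension four, the planes meet.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Proposition \ref{Pres} shows that $-\L$ is sectorial \cite[Proposition 2.1.11]{Lu}. Its domain is dense and compactly embedded. Hence the spectrum consists of isolated eigenvalues of finite algebraic multiplicity. The projections $\Pi_\ell$ preserve generalized eigenspaces. The three assertions thus follow from Propositions \ref{Pnon} and \ref{Prad} and Lemma \ref{Lone}.
\end{proof}

\section{The nonlinear problem}\label{S5}

\subsection{Well-posedness. Proof of Theorem \ref{T4}}

\begin{lemma}\label{Lan}
The map $\Nl$ is analytic from a neighborhood of $0$ in $D$ to $X$.
\end{lemma}

\begin{proof}
Let $\A$ be the space of functions whose projections $\Pi_\ell f$ are continuous for $0<|y|\le1$ and satisfy
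\[
\sum_{\ell\ge0}(1+\ell)^N\sup_r|\Pi_\ell f|_r<\infty .
\]
A spherical harmonic of degree $i$ is bounded by $C(1+i)^{(N-2)/2}$ times its $L^2$ norm. Its product with one of degree $j\ge i$ has components only in the $2i+1$ degrees between $j-i$ and $j+i$. For functions $f,g$ of degrees $i\le j$, we thus have
\[
\sum_\ell(1+\ell)^N|\Pi_\ell(fg)|_r\lesssim(1+i)^{N/2}(1+j)^N|f|_r|g|_r .
\]
It follows that $\A\subset L^\infty$ is a Banach algebra and that $\A\cdot X\subset X$.

A derivative changes the degree by at most one. Hence $\rho^3\grad^4w\in X$ for $w\in D$. Moreover, $w$ and $\rho^{j-1}\grad^jw$ belong to $\A$ for $1\le j\le3$. Here we use the one-dimensional Sobolev inequality in $r$ on $(0,3/4)$.

Let $Q_j$ denote any polynomial in
\[
y,\quad\rho,\quad\rho^iU^{(i)}/U,\quad(1+y\cdot\grad w)^{-1}\quad\text{and}\quad\rho^{i-1}\grad^iw\ \ (1\le i\le j).
\]
The radial factors are continuous on $\overline{B_1}$ by \eqref{asy}. Formula \eqref{chain} gives
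\[
\grad_\xi\big(e^{cw}U^p\rho^{-q}Q_j\big)=e^{(c-1)w}U^p\rho^{-q-1}Q_{j+1},
\]
where $Q_{j+1}$ is affine in $\rho^j\grad^{j+1}w$ if $j\ge1$. Starting from $u=e^{4w/n}U$, we obtain
\[
u^n\grad_\xi\laplace_\xi u=e^{(4/n+1)w}\,\frac{U^{n+1}}{\rho^3}\,Q_3,\qquad \Nl(w)=\frac{U^{n+1}}{\rho^4Z}\,Q_4+\frac{U}{\rho Z}\,Q_1 .
\]
The two coefficients in $\Nl$ are continuous on $\overline{B_1}$. For small $w$, the factor $(1+y\cdot\grad w)^{-1}$ is a convergent power series in $\A$. Since $Q_4$ is affine in $\rho^3\grad^4w$, the lemma follows.
\end{proof}

We write $\Nl(w)=\L w+G(w)$. By Lemma \ref{Lan}, $G$ is analytic and vanishes to second order at $0$. Hence
\begin{equation}\label{quad}
\|G(v)-G(\tilde v)\|_{\Y_{\gamma+\gamma'}(X)}\lesssim\big(\|v\|_{\Y_{\gamma'}(D)}+\|\tilde v\|_{\Y_{\gamma'}(D)}\big)\|v-\tilde v\|_{\Y_\gamma(D)}
\end{equation}
whenever $v$ and $\tilde v$ are small in $\Y_{\gamma'}(D)$.

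We also need maximal H\"older regularity for analytic semigroups with dense domain \cite[Theorem 4.3.5 and Section 4.4]{Lu}. Let $\gamma>0$ not be an eigenvalue, and let $\mathcal Q_\gamma$ be the spectral projection onto the part of the spectrum in $(\gamma,\infty)$. Then for $v_0\in\mathcal Q_\gamma D$ and $F\in\Y_\gamma(\mathcal Q_\gamma X)$, the solution of $\partial_\tau v+\L v=F$ with $v(0)=v_0$ lies in $C^1([0,\infty);X)$, and
\begin{equation}\label{mr}
\|v\|_{\Y_\gamma(D)}\lesssim\|v_0\|_D+\|F\|_{\Y_\gamma(X)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $\mathcal Q=\mathcal Q_{3/4}$. By Theorem \ref{T3}, the range of $I-\mathcal Q$ consists of the constants. Since $G$ is invariant under the addition of constants, \eqref{pert} splits for $v=\mathcal Qw$ and $c=w-v$ into
\[
\partial_\tau v+\L v=-\mathcal QG(v),\qquad \partial_\tau c=-(I-\mathcal Q)G(v).
\]
By \eqref{quad} and \eqref{mr}, the first equation defines a contraction on a small ball of $\Y_{3/4}(D)$. Its unique fixed point has norm $\lesssim\|w_0\|_D$. Then $G(v)\in\Y_{3/2}(X)$. Hence $c$ converges to a constant $w_\infty$, and $c-w_\infty$ has norm $\lesssim\|w_0\|_D^2$ in $\Y_{3/2}(\R)$.
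\end{proof}

\subsection{Expansion to all orders. Proof of Theorem \ref{T5}}

\begin{proof}[Proof of Theorem \ref{T5}]
Subtracting a constant, we may assume that $w_\infty=0$. By an exponential polynomial we mean a finite sum of terms $e^{-\lambda\tau}P(\tau)$ with $\lambda\in\Lambda$ and $P$ a polynomial. We show by induction that, for every $\gamma\notin\Lambda$, there is an exponential polynomial $w_\gamma$ with coefficients in $D$ such that $w-w_\gamma\in\Y_\gamma(D)$. In each step we are free to shift the origin of time. For $\gamma=3/4$, the claim holds with $w_\gamma=0$.

Suppose that it holds for $\gamma$, and let $\gamma'\in(\gamma,\gamma+1/2]\setminus\Lambda$. After a time shift, $w$ and $w_\gamma$ are small in $\Y_{3/4}(D)$. Then $G(w)-G(w_\gamma)\in\Y_{\gamma'}(X)$ by \eqref{quad}. We expand $G(w_\gamma)$ by Taylor's formula to a sufficiently high order. Since $\Lambda$ is closed under addition, this gives
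\[
\partial_\tau w+\L w=F_1+F_2,
\]
where $F_1$ is an exponential polynomial with coefficients in $X$ and $F_2\in\Y_{\gamma'}(X)$.

The resolvent of $\L$ has only poles. Hence there is an exponential polynomial $w_1$ with coefficients in $D$ that solves $\partial_\tau w_1+\L w_1=F_1$. By \eqref{mr}, $\mathcal Q_{\gamma'}(w-w_1)\in\Y_{\gamma'}(D)$. The remaining part of $w-w_1$ solves an ordinary differential equation in a finite-dimensional space on which all eigenvalues of $\L$ are smaller than $\gamma'$. Integrating from infinity, we write it as an element of $\Y_{\gamma'}(D)$ plus a solution of the homogeneous equation. The latter has no constant term, because $w\to0$, and so it is an exponential polynomial. This completes the induction. The coefficients of the terms with $\lambda<\gamma$ do not depend on $\gamma$, by the uniqueness of asymptotic expansions.

Finally, let $\mathcal P$ be the spectral projection onto the eigenvalue $1$. As this eigenvalue is semisimple, $\partial_\tau(e^\tau\mathcal Pw)=-e^\tau\mathcal PG(w)$. Since $G(w)\in\Y_{3/2}(X)$, the terms of the expansion with $\lambda<3/2$ solve the linear homogeneous equation. Hence $P_1$ is independent of $\tau$, and
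\[
P_1=\mathcal Pw_0-\int_0^\infty e^\tau\,\mathcal PG(w)\,d\tau=\mathcal Pw_0+O(\|w_0\|_D^2).
\]
By Theorem \ref{T3}, this function has the form $(a/Z)\,b\cdot y$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{An} S. Angenent, Large time asymptotics for the porous media equation, in \emph{Nonlinear Diffusion Equations and Their Equilibrium States I}, Springer, 1988.
\bibitem{BPW} F. Bernis, L. A. Peletier and S. M. Williams, Source type solutions of a fourth order nonlinear degenerate parabolic equation, \emph{Nonlinear Anal.} 18 (1992).
\bibitem{BW} A. J. Bernoff and T. P. Witelski, Linear stability of source-type similarity solutions of the thin film equation, \emph{Appl. Math. Lett.} 15 (2002).
\bibitem{CT} J. A. Carrillo and G. Toscani, Long-time asymptotics for strong solutions of the thin film equation, \emph{Comm. Math. Phys.} 225 (2002).
\bibitem{Co} W. A. Coppel, \emph{Dichotomies in Stability Theory}, Lecture Notes in Math. 629, Springer, 1978.
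\bibitem{FB} R. Ferreira and F. Bernis, Source-type solutions to thin-film equations in higher dimensions, \emph{European J. Appl. Math.} 8 (1997).
\bibitem{GH} V. A. Galaktionov and P. J. Harwin, On centre subspace behaviour in thin film equations, arXiv:0901.3995.
\bibitem{GGKO} L. Giacomelli, M. V. Gnann, H. Kn\"upfer and F. Otto, Well-posedness for the Navier-slip thin-film equation in the case of complete wetting, \emph{J. Differential Equations} 257 (2014).
\bibitem{GGO} L. Giacomelli, M. V. Gnann and F. Otto, Regularity of source-type solutions to the thin-film equation with zero contact angle and mobility exponent between 3/2 and 3, \emph{European J. Appl. Math.} 24 (2013).
\bibitem{Gn} M. V. Gnann, Well-posedness and self-similar asymptotics for a thin-film equation, \emph{SIAM J. Math. Anal.} 47 (2015).
\bibitem{GI} M. V. Gnann and S. Ibrahim, Well-posedness and stability of the self-similar profile for a thin-film equation with gravity, arXiv:2602.16549.
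\bibitem{GP} M. V. Gnann and M. Petrache, The Navier-slip thin-film equation for 3D fluid films: existence and uniqueness, \emph{J. Differential Equations} 265 (2018).
\bibitem{GW} M. V. Gnann and A. C. Wisse, Classical solutions to the thin-film equation with general mobility in the perfect-wetting regime, arXiv:2310.20400.
\bibitem{Ha} P. Hartman, \emph{Ordinary Differential Equations}, Wiley, 1964.
\bibitem{Ko} H. Koch, \emph{Non-Euclidean singular integrals and the porous medium equation}, Habilitation thesis, Heidelberg, 1999.
\bibitem{KW} D. S. Kurtz and R. L. Wheeden, Results on weighted norm inequalities for multipliers, \emph{Trans. Amer. Math. Soc.} 255 (1979).
\bibitem{Lu} A. Lunardi, \emph{Analytic Semigroups and Optimal Regularity in Parabolic Problems}, Birkh\"auser, 1995.
\bibitem{MPS} J. Mallet-Paret and H. L. Smith, The Poincar\'e--Bendixson theorem for monotone cyclic feedback systems, \emph{J. Dynam. Differential Equations} 2 (1990).
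\bibitem{MMS} D. Matthes, R. J. McCann and G. Savar\'e, A family of nonlinear fourth order equations of gradient flow type, \emph{Comm. Partial Differential Equations} 34 (2009).
\bibitem{MS} R. J. McCann and C. Seis, The spectrum of a family of fourth-order nonlinear diffusions near the global attractor, \emph{Comm. Partial Differential Equations} 40 (2015).
\bibitem{Sch} B. Schwarz, Totally positive differential systems, \emph{Pacific J. Math.} 32 (1970).
\bibitem{Se15} C. Seis, Invariant manifolds for the porous medium equation, arXiv:1505.06657.
\bibitem{Se18} C. Seis, The thin-film equation close to self-similarity, \emph{Anal. PDE} 11 (2018).
\bibitem{SW} C. Seis and D. Winkler, Invariant manifolds for the thin film equation, arXiv:2212.02262.
\bibitem{Si} L. Simon, Schauder estimates by scaling, \emph{Calc. Var. Partial Differential Equations} 5 (1997).
\end{thebibliography}

\end{document}
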